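\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\MT}{MT}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}{\bf Corollary}[section]
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{\LARGE\bf Minimal surfaces of finite total curvature:\\ omitted normals and periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gauss map of a non-flat complete minimal surface of finite total
curvature omits at most three values. Osserman's problem asks whether three
can occur. Its first open case, that of genus one, is settled here: at most
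two values are omitted. The same bound is obtained in every genus if the
underlying punctured Riemann surface is defined over the algebraic numbers.
In genus two the problem is reduced to finitely many one-parameter families;
the general problem remains open. The proofs evaluate one quadratic invariant
of the flux in two ways. A residue calculation shows that it is non-zero,
while a transcendence argument forces it to vanish. The latter uses, as an
external input, the recent proof by OpenAI of Grothendieck's period
conjecture for 1-motives.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The unit normal of a minimal surface in $\mathbb{R}^3$, projected
stereographically, is a meromorphic function $g$, the Gauss map. If the
surface is complete and not flat, then $g$ omits at most four values, and
Scherk's surfaces show that this is sharp~\cite{Fujimoto88}. If in addition
the total curvature is finite, Osserman~\cite{Osserman64} showed in 1964 that
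at most three values are omitted. The catenoid omits two, as do surfaces of
almost every topological type~\cite{MS94}. No example omitting three is
known, and it is generally conjectured that none exists.

Progress has come mainly from counting zeros and poles. Osserman ruled out
genus zero. Weitsman and Xavier~\cite{WX87} ruled out Gauss maps of degree
three, and Fang~\cite{Fang93} those of degree four. In genus one, it is known
from the work of Gackstatter~\cite{Gackstatter76}, Fang, and Kawakami,
Kobayashi and Miyaoka~\cite[Corollary~3.4]{KKM08} that a counterexample would
have only embedded ends, and that its Gauss map would be an unbranched
covering of the thrice-punctured sphere. There are infinitely many such
coverings of genus one. Each supports Weierstrass data with the correct zeros
and poles, so only the period condition can exclude them. (A proof of the
full conjecture was proposed in the preprint~\cite{JM16}. Later papers
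continue to list the problem as open~\cite{KW23,Matsumoto26,Katsuta26}, and
no use is made of that preprint here.)

\smallskip
\emph{Overview of results.}---It is shown that the Gauss map of a complete
minimal torus of finite total curvature omits at most two values, whatever
the number of ends. This follows from a result valid in every genus: the
same bound holds whenever the punctured Riemann surface, considered as an
affine curve, can be defined over $\Qb$. The Weierstrass data are not assumed
to be defined over $\Qb$. This distinction matters, because the period
problem is usually solved by adjusting a transcendental constant. In the
tori of Chen and Gackstatter~\cite{CG82} and of Costa~\cite{Costa84}, for
instance, $g$ is an algebraic function multiplied by a quotient of gamma
values.

These results fall short of the full conjecture. A counterexample of genus
at least two with transcendental moduli is not excluded. In genus two, its
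Gauss map is shown to factor through the hyperelliptic involution and to have
degree at most twelve, which leaves finitely many one-parameter families.

\smallskip
\emph{Methods.}---If $(g,\omega)$ are the Weierstrass data and $g$ omits
$a_1,a_2,a_3$, then
\begin{equation}
\label{eq:eta}
\eta=\frac{(\dd g)^2}{Q(g)^2\,\omega},\qquad Q(w)=(w-a_1)(w-a_2)(w-a_3),
\end{equation}
is a holomorphic 1-form on the compactified surface. The three flux classes
$\psi_1,\psi_2,\psi_3$ can be paired with $\eta$ by the classical residue
form of Serre duality. The sum of the squares of the three pairings turns out
to be a positive rational number divided by the discriminant of $Q$. Hence
the tensor $B=\sum_j\psi_j\otimes\psi_j$ has a non-zero component of Hodge
type $(0,2)$.

On the other hand, $B$ is real. When the curve is defined over $\Qb$, it is
also a multiple of an algebraic de Rham tensor. These two facts give
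relations of degree four between the periods of the curve and those of its
complex conjugate, in which the unknown transcendental constants no longer
appear. Such relations lie beyond the linear theory of
1-periods~\cite{HW22}, but are governed by Grothendieck's period conjecture.
They force the component of type $(0,2)$ to vanish.

\smallskip
\emph{The transcendence input.}---The case of the period conjecture that is
needed, that of 1-motives over $\Qb$, was obtained by OpenAI in December
2026~\cite{OpenAI26}. It is stated below as Theorem~\ref{thm:period}, and is
quoted on the basis of the account in~\cite[\S\S\,4.1--4.2]{Xiang26}. That
work is a recent preprint, accompanied by a Lean formalization, and its proof
is neither reproduced nor checked here. All the main results depend on it,
through Theorem~\ref{thm:diagonal} alone. A reader who does not wish to rely
on it should regard them as consequences of Grothendieck's conjecture for
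1-motives. The other results quoted are classical.

\smallskip
\emph{Structure of paper.}---Notation and quoted results are collected in
section~\ref{sec:norm}, and the main results are stated in
section~\ref{sec:main}. The two evaluations of the flux tensor occupy
section~\ref{sec:flux}, and they are compared in
section~\ref{sec:derivation}. Genus two is treated in
section~\ref{sec:two}. An example in section~\ref{sec:miss} provides a check
on the residue formula.

\section{Normalizations and periods}
\label{sec:norm}

Throughout, $X\colon M\to\mathbb{R}^3$ is a complete, non-flat, conformal
minimal immersion of finite total curvature, with $M$ connected and oriented.
By the theorems of Huber and Osserman (see~\cite{Osserman64,KKM08}),
$M=\Mb\setminus S$, where $\Mb$ is a compact Riemann surface and $S$ is a
finite non-empty set of ends. Moreover $X={\rm Re}\int\Phi$, where
\begin{equation}
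\Phi=(\Phi_1,\Phi_2,\Phi_3)=\nu(g)\,\omega,\qquad
\nu(w)=\left(\tfrac12(1-w^2),\ \tfrac{\ii}2(1+w^2),\ w\right),
\end{equation}
and the non-constant function $g$ and the 1-form $\omega$ are meromorphic on
$\Mb$. The vector-valued form $\Phi$ is holomorphic and nowhere zero on $M$.
At each $p\in S$ it has a pole of order $n_p+1$, with $n_p\ge1$. It is
convenient to put $n_p=-1$ for $p\in M$, so that $\ord_p\Phi=-n_p-1$ at every
point. The local degree of $g$ at $p$ is written $e_p$.

A dot will denote the complex bilinear product on $\mathbb{C}^3$, and a
vector $v$ is called null if $v\cdot v=0$. One has
\begin{equation}
\label{eq:dot}
\nu(a)\cdot\nu(b)=-\tfrac12(a-b)^2.
\end{equation}
The entries of $\nu(w)$ are a basis for the polynomials of degree at most
two. So if $G=(\alpha g+\beta)/(\gamma g+\delta)$ is a M\"obius transform of
$g$, there is a matrix $A\in GL_3(\mathbb{C})$ with
\begin{equation}
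\label{eq:goursat}
A\Phi=\nu(G)\,\omega_1,\qquad \omega_1=(\gamma g+\delta)^2\omega.
\end{equation}
Since $A$ preserves the null cone, $A^{\rm T}A$ is a non-zero scalar. This is
Goursat's transformation. It preserves the orders $-n_p-1$, though not in
general the period condition.

Let $H=H^1(M,\mathbb{Q})$. As $M$ is an affine curve, $H_{\mathbb C}$ is the
space of meromorphic 1-forms on $\Mb$ with poles in $S$, modulo the exact
ones. The Hodge subspace $F^1\subset H_{\mathbb C}$ consists of the classes
of forms with at most simple poles. Deligne's decomposition is
\begin{equation}
H_{\mathbb C}=I^{1,0}\oplus I^{0,1}\oplus I^{1,1},\qquad
F^1=I^{1,0}\oplus I^{1,1}.
\end{equation}
Here $I^{1,0}$ consists of the classes of the holomorphic forms on $\Mb$, the
space $I^{0,1}$ is its complex conjugate, and
$I^{1,1}=F^1\cap\overline{F^1}$. Types add in tensor products, so each
$T\in H_{\mathbb C}\otimes H_{\mathbb C}$ is a sum of components $T^{p,q}$.
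If $T$ is real, then $T^{q,p}=\overline{T^{p,q}}$.

Because $X$ is single-valued, all periods of $\Phi$ are purely imaginary.
Thus $[\Phi_j]=\ii\psi_j$, where the flux classes $\psi_j$ lie in
$H_{\mathbb R}$. The \emph{flux tensor} is
\begin{equation}
B=\sum_{j=1}^3\psi_j\otimes\psi_j=-\sum_{j=1}^3[\Phi_j]\otimes[\Phi_j].
\end{equation}
It is real, and it is unaffected by rigid motions of the surface.

Now let $U$ be any smooth curve over $\Qb\subset\mathbb{C}$, not necessarily
connected or complete. The mixed Hodge structure
$H^1(U(\mathbb{C}),\mathbb{Q})$ comes from a 1-motive over
$\Qb$~\cite[\S\,10.3]{Deligne74}. Its Mumford--Tate group $\MT$ is a
connected algebraic group over $\mathbb{Q}$. For each $z\in\mathbb{C}^*$, the
group $\MT(\mathbb{C})$ contains the operator $\mu(z)$ that acts on $I^{p,q}$
as multiplication by $z^p$~\cite{Andre92}. Choose a basis $(\varphi_i)$ of
the algebraic de Rham cohomology $H^1_{\rm dR}(U/\Qb)$ and a basis $(c_j)$ of
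$H_1(U(\mathbb{C}),\mathbb{Q})$.

\begin{theorem}[The period theorem for curves~\cite{OpenAI26}]
\label{thm:period}
If a polynomial with coefficients in $\Qb$ vanishes at the period matrix
$(\langle\varphi_i,c_j\rangle)$, then it vanishes at
$(\langle h\varphi_i,c_j\rangle)$ for every $h\in\MT(\mathbb{C})$.
\end{theorem}

\begin{remark*}
The theorem is often expressed by saying that the periods generate a field of
transcendence degree $\dim\MT$. The two forms are equivalent. Hodge classes
on 1-motives are absolute~\cite{Deligne82,Brylinski83}, so the orbit of the
period matrix is an irreducible variety over $\Qb$, of dimension $\dim\MT$.
Either form says that this orbit is the $\Qb$-Zariski closure of the period
matrix. Only the elements $h=\mu(z)$ will be used.
\end{remark*}

One more classical fact will be used without comment. If $k\subset\mathbb{C}$
is algebraically closed, then a finite covering of $\mathbb{P}^1$ whose
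branch values lie in $\mathbb{P}^1(k)$ can be defined over
$k$~\cite[Expos\'e~XIII]{SGA1}.

\section{Main results}
\label{sec:main}

\begin{definition*}
The surface has \emph{algebraic conformal type} if $M$ is biholomorphic to
$U(\mathbb{C})$ for some affine curve $U$ over $\Qb$. That is, the curve
$\Mb$ and the points of $S$ can be defined over $\Qb$.
\end{definition*}

\begin{theorem}
\label{thm:main}
The Gauss map of a non-flat complete minimal surface of finite total
curvature and algebraic conformal type omits at most two values.
\end{theorem}

Coverings of the thrice-punctured sphere have algebraic conformal type. This
leads to two corollaries in which there is no arithmetic hypothesis.

\begin{corollary}
\label{cor:cover}
The Gauss map of a complete minimal surface of finite total curvature is never
a finite unbranched covering of the sphere minus three points. Equivalently,
if a non-flat surface of this kind has genus $\gamma$ and $k$ ends, and its
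Gauss map has degree $d$ and omits three values, then $2\gamma-2+k>d$.
\end{corollary}

\begin{corollary}
\label{cor:torus}
The Gauss map of a non-flat complete minimal surface of finite total
curvature and genus one omits at most two values.
\end{corollary}

\begin{remark*}
The bound in Theorem~\ref{thm:main} and Corollary~\ref{cor:torus} is sharp.
Miyaoka and Sato constructed surfaces omitting two values on the square torus
punctured at its four 2-division points; see~\cite{MS94}
and~\cite[Remark~4.2]{KKM08}. Corollary~\ref{cor:cover} says that the
estimate $D_g\le2+(2\gamma-2+k)/d$ of~\cite{KKM08}, for the number $D_g$ of
omitted values, is never an equality with $D_g=3$.
\end{remark*}

In genus two the following possibility is all that remains.

\begin{theorem}
\label{thm:two}
Suppose that a non-flat complete minimal surface of finite total curvature
has genus two, and that its Gauss map omits three values. Then $g=R\circ x$,
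where $x\colon\Mb\to\mathbb{P}^1$ is the hyperelliptic map, and $R$ is a
rational function of degree $3,4,5$ or $6$ that is branched only over the
omitted values. The ends are the points over these values, and five of the
six Weierstrass points are ends. Up to Goursat transformations and scalar
multiples, the Weierstrass data lie in one of finitely many one-parameter
families.
\end{theorem}

\section{Two properties of the flux}
\label{sec:flux}

The two theorems of this section are independent of each other. The first is
elementary and assumes three omitted values. The second is arithmetic and
makes no assumption about omitted values.

\subsection{A residue formula}

\begin{definition*}
Let $\eta$ be a holomorphic 1-form on $\Mb$, and let $\varphi$ be a
meromorphic 1-form with poles in $S$. At each $p\in S$, choose a meromorphic
germ $f_p$ such that $\varphi-\dd f_p$ has at most a simple pole. Put
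\begin{equation}
L_\eta(\varphi)=\sum_{p\in S}\Res_p(f_p\,\eta).
\end{equation}
\end{definition*}

The germ $f_p$ is unique up to a holomorphic germ, so $L_\eta(\varphi)$ is
well defined. It is zero if $\varphi$ is exact, by the residue theorem. It is
also zero if $\varphi$ has at most simple poles, since one may then take
$f_p=0$. Therefore $L_\eta$ is a linear functional on $H_{\mathbb C}$ that
vanishes on $F^1$. Every component of a tensor other than the one of type
$(0,2)$ has a factor in $F^1$, so
\begin{equation}
\label{eq:LL}
(L_\eta\otimes L_\eta)(B)=(L_\eta\otimes L_\eta)(B^{0,2}).
\end{equation}

\begin{theorem}
\label{thm:residue}
Suppose that $g$ omits three values $a_1,a_2,a_3$, made finite by a rotation
of the surface. Then the form $\eta$ of~\eqref{eq:eta} is holomorphic on
$\Mb$, with
\begin{equation}
\label{eq:orders}
\ord_p\eta=
\begin{cases}
n_p-1,& g(p)\in\{a_1,a_2,a_3\},\\
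2(e_p-1)+n_p+1,& \text{otherwise}.
\end{cases}
\end{equation}
Moreover, if $\lambda_i=\sum_{g(p)=a_i}e_p^2/n_p$ and
$\Delta=(a_1-a_2)(a_1-a_3)(a_2-a_3)$, then
\begin{equation}
\label{eq:value}
(L_\eta\otimes L_\eta)(B)=
\frac{\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1}{\Delta^2}.
\end{equation}
In particular, $B^{0,2}\ne0$.
\end{theorem}

\begin{proof}
The orders of the two constituents of $\eta$ are as follows.
\begin{center}
\begin{tabular}{lll}
\hline
Value of $g(p)$ & $\ord_p(\dd g/Q(g))$ & $\ord_p\omega$\\
\hline\hline
one of the $a_i$ & $-1$ & $-n_p-1$\\
any other finite value & $e_p-1$ & $-n_p-1$\\
$\infty$ & $2e_p-1$ & $2e_p-n_p-1$\\
\hline
\end{tabular}
\end{center}
This gives~\eqref{eq:orders}. If $g(p)=a_i$ then $p$ is an end, because $a_i$
is omitted, and so $n_p\ge1$. Hence $\eta$ is holomorphic.

Apply $L_\eta$ to the three components of $\Phi$. At an end $p$, the
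vector-valued germ $f_p$ has a pole of order $n_p$. If $g(p)$ is not one of
the $a_i$, then $\eta$ vanishes at $p$ to order at least $n_p+1$, and there
is no contribution. If $g(p)=a_i$, take a local coordinate $u$ centred at
$p$, and write $\omega=c\,u^{-n_p-1}(1+O(u))\,\dd u$. Then
\begin{equation*}
\eta=\frac{e_p^2}{c\,Q'(a_i)^2}\,u^{n_p-1}(1+O(u))\,\dd u,\qquad
f_p=-\frac{c}{n_p}\,\nu(a_i)\,u^{-n_p}+O(u^{1-n_p}).
\end{equation*}
The unknown coefficient $c$ cancels from the residue, and summing gives
\begin{equation}
\label{eq:vector}
L_\eta(\Phi)=-\sum_{i=1}^3\lambda_i\,\frac{\nu(a_i)}{Q'(a_i)^2}.
\end{equation}
Each $\nu(a_i)$ is null. For $i\ne j$ one has
$Q'(a_i)^2Q'(a_j)^2=(a_i-a_j)^2\Delta^2$, so by~\eqref{eq:dot},
\begin{equation*}
\frac{\nu(a_i)}{Q'(a_i)^2}\cdot\frac{\nu(a_j)}{Q'(a_j)^2}=-\frac1{2\Delta^2}.
\end{equation*}
Since $(L_\eta\otimes L_\eta)(B)=-L_\eta(\Phi)\cdot L_\eta(\Phi)$,
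equation~\eqref{eq:value} follows. The map $g\colon\Mb\to\mathbb{P}^1$ is
surjective, so each $\lambda_i$ is positive. The right side
of~\eqref{eq:value} is therefore non-zero, and $B^{0,2}\neq0$
by~\eqref{eq:LL}.
\end{proof}

\begin{remark*}
The derivation of~\eqref{eq:orders} uses only the orders of $\Phi$. It
applies equally to any Goursat transform $(G,\omega_1)$ for which the omitted
values are finite.
\end{remark*}

\subsection{The Hodge type of the flux tensor}

\begin{theorem}
\label{thm:diagonal}
Suppose that $M=U(\mathbb{C})$ for an affine curve $U$ over $\Qb$, and that
some M\"obius transform $G$ of $g$, with complex coefficients allowed, is
defined over $\Qb$. Then $B^{p,q}=0$ whenever $p\ne q$.
\end{theorem}

\begin{proof}
It may be assumed that $B\ne0$. First, $B$ is shown to be proportional to an
algebraic de Rham tensor. In~\eqref{eq:goursat}, the divisor of $\omega_1$ is
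\begin{equation*}
2\,G^*(\infty)-\sum_{p\in S}(n_p+1)\,p,
\end{equation*}
which is defined over $\Qb$. The 1-forms having this divisor, together with
zero, make up a one-dimensional space defined over $\Qb$. So
$\omega_1=c\,\omega_0$, with $c\in\mathbb{C}^*$ and $\omega_0$ defined over
$\Qb$. Put $(\varphi_1,\varphi_2,\varphi_3)=\nu(G)\omega_0$. These are
regular 1-forms on $U$, defined over $\Qb$. Since $A^{\rm T}A$ is a non-zero
scalar,
\begin{equation}
T:=\sum_{j=1}^3[\varphi_j]\otimes[\varphi_j]=\kappa B
\end{equation}
for some $\kappa\in\mathbb{C}^*$.

Next, let $M'$ be the surface $M$ with the opposite complex structure. It is
the set of complex points of the conjugate curve $U'$, which is also defined
over $\Qb$. The conjugates $\overline{\varphi}_j$ are regular 1-forms on
$U'$, defined over $\Qb$. The rational cohomology of $M'$ is the same space
$H$, but its Hodge subspace is $\overline{F^1}$, and the roles of $I^{1,0}$
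and $I^{0,1}$ are exchanged. Because $B$ is real,
\begin{equation}
T':=\sum_{j=1}^3[\overline{\varphi}_j]\otimes[\overline{\varphi}_j]
=\overline{\kappa}B.
\end{equation}
Thus $T$ and $T'$ are linearly dependent. Explicitly, for any four rational
cycles $c_1,\dots,c_4$,
\begin{equation}
\label{eq:quartic}
\langle T,c_1\otimes c_2\rangle\,\langle T',c_3\otimes c_4\rangle
-\langle T,c_3\otimes c_4\rangle\,\langle T',c_1\otimes c_2\rangle=0.
\end{equation}
The constant $\kappa$ does not occur here. Expanding the classes of
$\varphi_j$ and $\overline{\varphi}_j$ in algebraic de Rham bases shows
that~\eqref{eq:quartic} is a polynomial relation, with coefficients in $\Qb$,
among the periods of the disjoint union $U\sqcup U'$.

Apply Theorem~\ref{thm:period} to this union, with $h=\mu(2)$. In terms of
the decomposition belonging to $M$, this operator multiplies $I^{p,q}$ by
$2^p$ on the summand $H^1(M)$, and by $2^q$ on the summand $H^1(M')$. The
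relations~\eqref{eq:quartic} continue to hold for the transformed tensors.
Hence
\begin{equation*}
\sum_{p,q}2^pB^{p,q}\qquad\text{and}\qquad\sum_{p,q}2^qB^{p,q}
\end{equation*}
are linearly dependent. It follows that $p-q$ takes the same value on all the
non-zero components of $B$. But if $B^{p,q}$ is non-zero, then so is its
conjugate $B^{q,p}$. The common value is therefore zero.
\end{proof}

\begin{remark*}
The Chen--Gackstatter torus satisfies the hypotheses, and the conclusion can
be checked directly. Its automorphism of order four is induced by an isometry
of $\mathbb{R}^3$, and so fixes $B$. It acts as $-1$ on the tensors of types
$(2,0)$ and $(0,2)$, so $B$ has type $(1,1)$.
\end{remark*}

\section{Derivation of main results}
\label{sec:derivation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $M=U(\mathbb{C})$ with $U$ defined over $\Qb$, and that $g$
omits three values. Let $G$ be a M\"obius transform of $g$ that omits
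$0,1,\infty$. The divisors of $G$ and $1-G$ are supported on $S$, so they are
defined over $\Qb$. Hence $G=c_1f_1$ and $1-G=c_2f_2$, with
$f_1,f_2\in\Qb(U)$ and $c_1,c_2\in\mathbb{C}^*$. Since $G$ is not constant,
$f_1$ and $f_2$ are linearly independent over $\mathbb{C}$. The equation
$c_1f_1+c_2f_2=1$ is thus a linear system over $\Qb$ with a unique solution,
and that solution is algebraic. So $G$ is defined over $\Qb$.

Theorem~\ref{thm:diagonal} now gives $B^{0,2}=0$, which contradicts
Theorem~\ref{thm:residue}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Suppose that $g$ is a finite unbranched covering of the complement of three
points. After a M\"obius transformation, its extension to $\Mb$ is branched
only over $0,1,\infty$, and $S$ is the preimage of these points. So $M$ has
algebraic conformal type, contrary to Theorem~\ref{thm:main}.

For the second statement, let $S_0\subset S$ be the preimage in $\Mb$ of
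three omitted values. The Riemann--Hurwitz formula gives
\begin{equation*}
2\gamma-2+k=d+\sum_{p\notin S_0}(e_p-1)+|S\setminus S_0|.
\end{equation*}
The right side equals $d$ exactly when $g$ is a covering of the kind just
excluded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Suppose that three values are omitted. A non-zero holomorphic 1-form on a
torus has no zeros. By~\eqref{eq:orders}, every point $p$ not lying over an
omitted value then has $e_p=1$ and $n_p=-1$. That is, it is neither a
critical point nor an end. So $g$ is an unbranched covering of the
thrice-punctured sphere, as was already known~\cite{Gackstatter76,KKM08}.
This contradicts Corollary~\ref{cor:cover}.
\end{proof}

\section{Surfaces of genus two}
\label{sec:two}

In genus two the form $\eta$ has two zeros, and this leaves room for one
further critical value. The proof of Theorem~\ref{thm:two} shows that this
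value must be transcendental, and then lets it vary.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take a Goursat transform $(G,\omega_1)$ whose omitted values are $0,1,-1$.
Put $Q(w)=w^3-w$ and $\eta=(\dd G)^2/(Q(G)^2\omega_1)$.

\smallskip
\emph{The extra point.}---By Corollary~\ref{cor:cover}, there is a point $W$,
not lying over an omitted value, which is an end or a critical point.
By~\eqref{eq:orders}, $\ord_W\eta\ge2$. So the divisor of $\eta$ is $2W$. It
follows that $W$ is a Weierstrass point, that it is the only point with the
stated property, and that $n_p=1$ at every end over an omitted value.

If $W$ were an end, then $e_W=1$, and $G$ would be branched only over
$0,\pm1$. The curve $\Mb$ would then be defined over $\Qb$, together with its
Weierstrass points and the fibres over $0,\pm1$. This is excluded by
Theorem~\ref{thm:main}. Hence $W\in M$ and $e_W=2$, and $S$ is the preimage
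of $\{0,\pm1\}$. The remaining branch value $t=G(W)$ cannot lie in
$\mathbb{P}^1(\Qb)$, again by Theorem~\ref{thm:main}.

\smallskip
\emph{Factorization.}---The triple $(\Mb,G,W)$ is defined over a finite
extension of $\Qb(t)$. Since $t$ is transcendental, it is a generic member of
an algebraic family in which the branch value varies. Restricting to a small
disc $D$ about $t$ gives a holomorphic family $\tau\colon\mathcal{M}\to D$ of
curves of genus two, with a map $G\colon\mathcal{M}\to\mathbb{P}^1$. On each
fibre, the ramification over $0,\pm1$ is the same. The only other critical
point $W_\tau$ is simple, is a Weierstrass point, and satisfies
$G(W_\tau)=\tau$. Let $\iota$ be the fibrewise hyperelliptic involution.

Define a meromorphic vector field $\xi$ on $\mathcal{M}$ by $\xi(\tau)=1$ and
$\xi(G)=0$. Near a point over $a\in\{0,\pm1\}$, there are coordinates
$(u,\tau)$ with $G=a+u^e$, and $\xi=\partial_\tau$ is holomorphic. Near
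$W_\tau$, there are coordinates with $G=\tau+u^2$, and
\begin{equation*}
\xi=\partial_\tau-\frac1{2u}\,\partial_u.
\end{equation*}
Thus $\xi$ has a simple pole along the curve of points $W_\tau$, and no other
pole. The same is true of $\iota_*\xi$, because $\iota$ fixes this curve. On
each fibre, $\xi-\iota_*\xi$ is then a tangent vector field with at most one
simple pole. It is a section of a line bundle of degree $-2+1<0$, and so it
vanishes. Therefore $\xi(G\circ\iota)=0$.

Near a general point of the fibre $\tau=t$, the functions $G,\tau$ are
coordinates, in which $\xi=\partial_\tau$. So $G\circ\iota=F(G)$ there, with
$F$ independent of $\tau$. Let $P$ be an irreducible polynomial such that
$P(G,G\circ\iota)=0$ on this fibre. Then $P(w,F(w))=0$ identically, and by
analytic continuation $P(G,G\circ\iota)=0$ on all of $\mathcal{M}$.
Evaluating at $W_\tau$ gives $P(\tau,\tau)=0$ for every $\tau\in D$. Being
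irreducible, $P(w,w')$ is a constant multiple of $w-w'$. Hence
$G\circ\iota=G$, and $G=R_0\circ x$ for a rational function $R_0$.

Put $s=x(W)$. Since $e_W=2$, the function $R_0$ is unramified at $s$. Any
other critical point of $R_0$ gives a critical point of $G$ different from
$W$. So $R_0$ is branched only over $0,\pm1$. If its degree is $r$, the
Riemann--Hurwitz formula shows that $Z=R_0^{-1}\{0,\pm1\}$ has $r+2$ points.
The five Weierstrass points other than $W$ are critical for $G$, so their
images $b_1,\dots,b_5$ under $x$ lie in $Z$. In particular, $r\ge3$.

\smallskip
\emph{The degree.}---Choose the coordinate $x$ so that $R_0$ has algebraic
coefficients and $\infty\notin Z$. The points of $Z$ are then algebraic,
while $s$ is transcendental because $R_0(s)=t$. The curve is
$y^2=(x-s)\prod_i(x-b_i)$, and $\eta$ is a multiple of $(x-s)\,\dd x/y$. So
\begin{equation}
\label{eq:omegatwo}
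\omega_1={\rm const}\times
\frac{R_0'(x)^2}{Q(R_0(x))^2}\,\frac{y\,\dd x}{x-s}.
\end{equation}
Let $x_0\in Z$ be different from the $b_i$, and put $a=R_0(x_0)$. At either
of the two ends over $x_0$,
\begin{equation*}
\omega_1=c\,\frac{1+\rho\,(x-x_0)+\cdots}{(x-x_0)^2}\,\dd x,\qquad
\rho=\rho_0-\frac1{2(x_0-s)},
\end{equation*}
where $c\ne0$ and $\rho_0\in\Qb$. Note that $\rho\ne0$, since $s$ is
transcendental. The residue of $\Phi$ at this end is
\begin{equation}
\label{eq:restwo}
c\,A^{-1}\bigl[\rho\,\nu(a)+R_0'(x_0)\,\nu'(a)\bigr].
\end{equation}
It is non-zero, because $\nu(a)$ and $\nu'(a)$ are independent, and it is
real by the period condition. A non-zero real vector is not null, so
$R_0'(x_0)\ne0$.

The vector~\eqref{eq:restwo} is orthogonal to the null vector
$A^{-1}\nu(a)$, and the real vectors with this property form a line. If two
such points $x_0\neq x_1$ lay over the same value $a$, their residues would
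therefore be proportional. The quotient $\rho/R_0'$ would take the same value
at both. As functions of $s$, these two quotients have poles at the distinct
points $x_0$ and $x_1$. So this would be a non-trivial algebraic equation for
$s$, which is impossible. Hence $Z$ contains at most three points besides the
$b_i$. Thus $r+2\le8$, and $r\le6$.

Up to a change of the coordinate $x$, there are finitely many functions $R_0$
of degree at most six branched only over $0,\pm1$. For each of them there are
finitely many choices of the $b_i$. By~\eqref{eq:omegatwo}, the remaining
parameter $s$ determines the data up to a scalar. Undoing the Goursat
transformation gives $g=R\circ x$, as stated.
\end{proof}

Theorem~\ref{thm:period} concerns curves over $\Qb$, and so gives no
information about the transcendental members of these families. This is the
point at which the present method stops.

\section{A near miss}
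\label{sec:miss}

The simplest data with three omitted values live on the equianharmonic torus
$y^3=g^3-1$, punctured at the three points where $y=0$. They are given by
$\omega=\dd g/y^4$, and belong to the case of degree three excluded
in~\cite{WX87}. The omitted values are the cube roots of unity. Each end has
$e_p=3$ and $n_p=1$, and $\eta=\dd g/y^2$. Two of the three period conditions
hold automatically, because
\begin{equation*}
\omega=-\dd(g/y),\qquad g^2\omega=-\dd(1/y).
\end{equation*}
Here $\lambda_i=9$ and $Q'(a)^2=9a^4$, so formula~\eqref{eq:vector}, whose
proof does not use the period condition, gives
\begin{equation*}
L_\eta(\Phi)=-\sum_{a^3=1}a^2\nu(a)=(0,0,-3).
\end{equation*}
The two zero entries agree with the exactness of $\omega$ and $g^2\omega$.
The square of the third agrees with the general value
$-(\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1)/\Delta^2
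=-243/(-27)=9$.

For $\zeta={\rm e}^{2\pi\ii/3}$, the automorphism $y\mapsto\zeta y$ fixes the
ends. It multiplies $\eta$ by $\zeta$, and $\Phi_3=g\omega$ by
$\overline{\zeta}$. So $\Phi_3$ has no residues, and its class is a non-zero
multiple of $[\overline{\eta}]$. Its periods span a lattice, and no constant
factor can make them all imaginary. In this example the tensor
$\sum_j[\Phi_j]\otimes[\Phi_j]$ is purely of type $(0,2)$, which is the type
that Theorem~\ref{thm:diagonal} forbids.

\end{document}
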